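\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\Ha}{\mathscr{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Pot}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Dir}{\mathcal{D}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Tr}{Tr}

\title[The Shapiro--Lopatinskii Theorem in Rough Domains]
{The Shapiro--Lopatinskii Theorem and the Index Formula in Rough Domains in $\R^n$}
\author{Claude}
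\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Agmon and Calder\'on called for a potential theory that would apply to general elliptic systems. We develop one in chord-arc
domains whose unit normal has small or vanishing mean oscillation, for homogeneous constant coefficient systems of any order and
general boundary conditions. If the normal is in VMO, an $L^p$ boundary problem is Fredholm exactly when the Shapiro--Lopatinskii
condition holds, and singular integral operators on the boundary obey the Atiyah--Singer formula. The VMO hypothesis is sharp.
If the normal is small in BMO, every Shapiro--Lopatinskii problem is well posed, and so is the Neumann problem for $\Delta^m$.
The main tool is a symbol calculus for singular integrals which needs no parametrization of the boundary.
\end{abstract}

\maketitle

\section{Main Results}

Elliptic boundary value problems in smooth domains are governed by two theorems: the Shapiro--Lopatinskii criterion for the Fredholm
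property \cite{ADN}, \cite{Se}, and the index formula \cite{AS}. Agmon \cite{Ag} and Calder\'on \cite{Ca} proposed to treat general
elliptic equations on less regular domains by layer potentials. Beyond the Lipschitz class, this program has largely depended on
finding, for each operator, a double layer whose kernel contains the factor $\nu(y)\cdot(x-y)$. Andrade, Mitrea, Mitrea and Mitrea
\cite{AMMM} recently found such a potential for $\Delta^m$ and used it to solve the Dirichlet and Regularity problems. We show that both
classical theorems hold in these rough domains without any such structure.

Let $n\geq2$, and let $\Omega\subset\R^n$ be an Ahlfors regular domain with boundary $\Sigma$, surface measure $\sigma$ and outward
unit normal $\nu$. Let $L=\sum_{|\alpha|=N}A_\alpha\partial^\alpha$ be an $M\times M$ system with constant complex coefficients and
$\det L(\zeta)\neq0$ for $\zeta\in\R^n\setminus\{0\}$. Fix $0\leq k\leq N-1$ and $1<p<\infty$. With $\N$ the nontangential maximal
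operator, set
\[
\Ha:=\big\{V=\nabla^ku:\ Lu=0\text{ in }\Omega,\ \N V\in L^p(\Sigma),\ \text{the nontangential trace $V|_\Sigma$ exists a.e.}\big\},
\]
normed by $\|\N V\|_p$. For orthonormal $\omega,\xi\in\R^n$ put $D=D_{\omega,\xi}:=i\xi+\omega\frac{d}{dt}$, and let
$\M(\omega,\xi)$ be the space of solutions of $L(D)v=0$ which decay as $t\to-\infty$. Then $e^{ix\cdot\xi}v(x\cdot\omega)$ is a
null-solution of $L$ in the half-space with outward normal $\omega$. We assume throughout that these solutions are determined by
their traces of order $k$:
\begin{equation}\label{H}
v\mapsto D^kv(0):=\big(D^\gamma v(0)\big)_{|\gamma|=k}\ \text{ is injective on every }\M(\omega,\xi).
\end{equation}
Call its image $\M_k(\omega,\xi)$. Without \eqref{H}, no condition on $\nabla^ku|_\Sigma$ can be elliptic for all normals. It always
holds for $k=N-1$. By Plancherel's theorem it holds for $k\geq m-1$ if $N=2m$ and $L$ satisfies the Legendre--Hadamard condition, and in
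that case $\dim\M=mM$.

To allow variable coefficients in the boundary conditions, fix a compact set $\K\subset S^{n-1}\times\R^d$, $d\geq0$, and a
measurable map $\theta=(\nu,b):\Sigma\to\K$. Let $\Sp$ be the set of pairs $(\vartheta,\xi)$, where $\vartheta\in\K$ and $\xi$ is a
unit vector orthogonal to the first component $\omega$ of $\vartheta$. A \emph{kernel} is an odd function
$K\in C^\infty(\R^n\setminus\{0\})$, homogeneous of degree $1-n$. We write $T_Kf(x):={\rm p.v.}\int_\Sigma K(x-y)f(y)\,d\sigma(y)$.
An \emph{expression} is a matrix whose entries are finite sums of finite products of operators $T_K$ and multiplications by
$\varphi(\theta)$, $\varphi\in C(\K)$. Its \emph{symbol} is the function on $\Sp$ obtained by substituting
\[
\s(\varphi(\theta)):=\varphi(\vartheta),\qquad \s(T_K):=\frac1{2\pi}\,{\rm p.v.}\int_\R\widehat K(\xi+\tau\omega)\,d\tau .
\]
A \emph{data space} is a closed subspace $Y\subseteq L^p(\Sigma)^r$ for which there are expressions $G,Q$ with
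\begin{equation}\label{adm}
\ran G\subseteq Y\subseteq\ker Q,\qquad \ran\s(G)=\ker\s(Q)=:Y(\vartheta,\xi)\ \text{ at each point of }\Sp .
\end{equation}
Given an expression $B$ which maps the traces of $\Ha$ into $Y$, we study the problem
\begin{equation}\label{BVP}
Lu=0\ \text{ in }\Omega,\qquad \nabla^ku\in\Ha,\qquad B\big(\nabla^ku|_\Sigma\big)=f\in Y.
\end{equation}
Its Shapiro--Lopatinskii condition reads
\begin{equation}\label{SL}
\s(B)(\vartheta,\xi):\M_k(\omega,\xi)\longrightarrow Y(\vartheta,\xi)\ \text{ is bijective for each }(\vartheta,\xi)\in\Sp.
\end{equation}

\begin{theorem}[\underline{General Elliptic Boundary Problems in Rough Domains}]\label{main}\
\begin{enumerate}[label=\textit{(\roman*)}]
\item Assume \eqref{SL}. There are $\delta,C>0$, depending only on $L,k,p,\K$, the expressions $B,G,Q$, and the Ahlfors regularity
constants, with the following property. If $\|\theta\|_{\rm BMO}<\delta$, then for each $f\in Y$ problem \eqref{BVP} has a solution,
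unique modulo polynomials of degree $<k$, and $\|\N(\nabla^ku)\|_p\leq C\|f\|_p$.
\item Let $\Omega$ be a bounded chord-arc domain, let $\theta\in{\rm VMO}$, and let $\K$ be the essential range of $\theta$. Then
$V\mapsto B(V|_\Sigma)$ is Fredholm from $\Ha$ to $Y$ if and only if \eqref{SL} holds.
\end{enumerate}
\end{theorem}

Taking $Y=L^p(\Sigma)^r$ and $B$ a matrix function covers oblique derivative and traction problems, as well as local boundary
conditions for first-order systems. The space $\W_k$ of top-order components of Whitney arrays is also a data space (Lemma~\ref{whit}).
For $N=2m$, the Dirichlet problem is the case $k=m-1$, $B=I$, $Y=\W_{m-1}$. The Regularity problem is the case in which $k=m$, $B$
removes the component along $(\nu^\gamma)_\gamma$, and $Y=B\W_m$. The higher-order Neumann problem involves derivatives that have no
traces, but it yields to the same method.

\begin{theorem}[\underline{The Higher-Order Neumann Problem}]\label{neu}
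Let $L=\sum_{|\alpha|=|\gamma|=m}A_{\alpha\gamma}\partial^{\alpha+\gamma}$ satisfy the Legendre--Hadamard condition, and let $k=m$.
Assume that $v=0$ is the only element of any $\M(\omega,\xi)$ such that
\begin{equation}\label{NSL}
\sum\int_{-\infty}^0A_{\alpha\gamma}D^\gamma v\cdot\overline{D^\alpha w}\,dt=0\quad\text{for all }w\in C_c^\infty(\R)^M.
\end{equation}
There is $\delta>0$, depending only on the $A_{\alpha\gamma}$, on $p$ and on the Ahlfors regularity constants, such that if
$\|\nu\|_{\rm BMO}<\delta$, then for each $f=(f_\beta)_{|\beta|=m-1}\in L^p$ there is exactly one $\nabla^mu\in\Ha$ with
\begin{equation}\label{NP}
\sum\int_\Omega A_{\alpha\gamma}\partial^\gamma u\cdot\partial^\alpha\varphi\,dx
=\sum\int_\Sigma f_\beta\cdot\partial^\beta\varphi\,d\sigma\quad\text{for all }\varphi\in C_c^\infty(\R^n)^M.
\end{equation}
It satisfies $\|\N(\nabla^mu)\|_p\leq C\|f\|_p$.
\end{theorem}

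Letting $w$ tend to $v$ in \eqref{NSL} shows that this applies to $\Delta^m$, for every $m$, with
$A_{\alpha\gamma}=\frac{m!}{\alpha!}\delta_{\alpha\gamma}$.

We turn to the index. The set $\Sp$ is the sphere bundle of the vector bundle $\mathcal E\to\K$ with fibers $\omega^\perp$. An
invertible symbol therefore defines a class in $K^0_c(\mathcal E)$. As $\mathcal E\oplus\R=\K\times\R^n$, suspension and Bott
periodicity turn this into a class $\kappa\in K^{n-1}(\K)$, which extends to a compact neighborhood $\K'$ of $\K$ in $\R^{n+d}$. For
$x\in\Omega$, let $\widetilde\theta(x)$ be the average of $\theta$ against $(2\,{\rm dist}(x,\Sigma)-|x-y|)_+\,d\sigma(y)$. If
$\theta\in{\rm VMO}$, then $\widetilde\theta$ takes values in $\K'$ near $\Sigma$.

\begin{theorem}[\underline{Symbols and the Index Formula}]\label{index}
Let $\Omega,\theta,\K$ be as in Theorem~\ref{main}{\it (ii)}, and let $A$ be a square expression. Then $A$ is compact on $L^p$ if and
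only if $\s(A)=0$, and Fredholm on $L^p$ if and only if $\s(A)$ is invertible. In the latter case
\begin{equation}\label{ind}
\ind A=\varepsilon_n\big\langle{\rm ch}(\widetilde\theta^{\,*}\kappa),[\partial\Omega']\big\rangle
\end{equation}
for every sufficiently large smooth $\Omega'\Subset\Omega$. The sign $\varepsilon_n=\pm1$ depends only on $n$ and on orientation
conventions.
\end{theorem}

When $\Sigma$ and $\theta$ are smooth, \eqref{ind} is the Atiyah--Singer formula for a hypersurface. The last result shows that
the theory stops at ${\rm VMO}$.

\begin{theorem}[\underline{Sharpness}]\label{sharp}
Let $\Omega$ be any bounded chord-arc domain with $\nu\notin{\rm VMO}$. There are a first-order system and a matrix $B$, polynomial
in $\nu$, which satisfy \eqref{SL} with $Y=L^2(\Sigma)^r$ for all normals, and for which the boundary problem fails to be Fredholm
on at least one side of $\Sigma$.
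\end{theorem}

The closest earlier work is that of Hofmann, Mitrea and Taylor \cite{HMT2}. Extending results for $C^1$ domains \cite{FJR},
\cite{LSS}, they built a symbol calculus, and applied it to boundary problems, on \emph{Lipschitz} surfaces with normal in ${\rm VMO}$.
There one can use graph coordinates. The boundaries considered here may spiral, and need not be graphs in any neighborhood of a given point. For
such boundaries, kernels with the factor $\nu(y)\cdot(x-y)$ are treated in \cite{HMT1}, \cite{M5}, \cite{GHA}, \cite{AMMM}, and the
resulting estimates are an essential input below. The index of Toeplitz operators on uniformly rectifiable domains was studied by
Mitrea, Mitrea and Taylor \cite{MMT}. We borrow their cobordism strategy, along with the averaging method of Brezis and Nirenberg
\cite{BN}. Theorem~\ref{sharp} is related to the characterization of ${\rm VMO}$ normals by compactness in \cite{HMT1}. For the
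biharmonic Neumann problem in Lipschitz domains, see Verchota \cite{Ve}.

The new idea is that the composition law for singular integrals can be obtained algebraically. The divergence theorem gives two exact
quadratic identities between such operators. Modulo the operators already known to be small, these identities force every $T_K$ to be a
function of $\nu$ and the Riesz transforms. A duality argument then places a Calder\'on projector (cf.\ \cite{Se}) for $\Ha$ in the same
algebra. Unlike \cite{AMMM}, we work only with Lebesgue spaces, and our threshold $\delta$ is not explicit.

\section{Background Material}\label{back}

Ahlfors regular domains and $\N$ are defined as in \cite[\S2]{AMMM}. The $L^p$ norms of $\N$ for different apertures are equivalent,
and traces are taken along every aperture. A \emph{chord-arc domain} is an Ahlfors regular domain for which $\Omega_+:=\Omega$ and
$\Omega_-:=\R^n\setminus\overline\Omega$ are connected NTA domains. Its boundary is uniformly rectifiable \cite{DJ}. Dot products and
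transposes are bilinear, and $\widehat K(\zeta)=\int e^{-ix\cdot\zeta}K(x)\,dx$. We use the following known facts.

\begin{enumerate}[label=(F\arabic*)]
\item If $\|\nu\|_{\rm BMO}$ is small in terms of $n$ and the Ahlfors regularity constants, then $\Omega$ is a chord-arc domain with
unbounded boundary and controlled constants \cite[Ch.~2]{M5}, \cite[Vol.~V, Theorem~3.1.5]{GHA}.

\item Let $\Sigma$ be uniformly rectifiable, and set $\mathcal T_Kf(x):=\int_\Sigma K(x-y)f(y)\,d\sigma(y)$ off $\Sigma$. The maximal
truncation of $T_K$ and the operators $\N\mathcal T_K$ on either side are bounded on $L^p$, with norms at most
$C\|K\|_{C^l(S^{n-1})}$ for some $l=l(n)$. Principal values exist a.e., and the traces of $\mathcal T_Kf$ from $\Omega_\pm$ are
$T_Kf\pm\frac1{2i}\widehat K(\nu)f$ \cite[\S3]{HMT1}.

\item Let $\Omega$ be bounded or $\Sigma$ unbounded. If $J\in C^1(\Omega)^n$ has a trace a.e., $\N J\in L^1(\Sigma)$ and
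${\rm div}\,J\in L^1(\Omega)$, then $\int_\Omega{\rm div}\,J=\int_\Sigma\nu\cdot J\,d\sigma$ \cite[Vol.~I, Theorem~1.2.1]{GHA}.

\item In a chord-arc domain, $\|[h,T_K]\|_{L^p\to L^p}\leq C\|h\|_{\rm BMO}$. If $K_0$ is smooth off the origin, even, and homogeneous
of degree $-n$, then the $L^p$ norm of $\sum_aT_{z_aK_0}\nu_a$ tends to $0$ with $\|\nu\|_{\rm BMO}$, for fixed Ahlfors regularity
constants. If $\Omega$ is bounded and $h,\nu\in{\rm VMO}$, both operators are compact \cite[\S2, \S4]{HMT1}, \cite[Ch.~4]{M5}.

\item (Allan's local principle \cite[Ch.~1]{BS}.) Let $\mathcal Z$ be a closed unital central subalgebra of a Banach algebra. An
element is invertible if it is invertible modulo the closed ideal generated by each maximal ideal of $\mathcal Z$.
\end{enumerate}

We write $E_\Delta$ for the fundamental solution of $\Delta$, and $R:=T_{\nabla E_\Delta}$ for the vector of Riesz transforms. Its
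symbol is $-i\xi/2$.

Two situations will be treated at once.
\begin{itemize}
\item In the \emph{compact regime}, $\Omega,\theta,\K$ are as in Theorem~\ref{main}{\it (ii)}, and \emph{negligible} means compact.
\item In the \emph{flat regime} we are given a sequence $(\Omega_i,\theta_i)$ with uniform Ahlfors regularity constants and
$\|\theta_i\|_{\rm BMO}\to0$. An operator is a bounded sequence of operators on $L^p(\Sigma_i)$, and it is \emph{negligible} if its norms
tend to $0$. All assertions are meant for large $i$, with uniform constants. Finite rank and finite codimension mean rank and
codimension zero, and Fredholm means invertible.
\end{itemize}
In either regime, $\Al$ is the norm closure of the set of sums of an expression and a negligible operator. We use the same letter
for scalar and matrix operators. Since $T_K^\top=-T_K$, transposition maps the algebra for $p'=p/(p-1)$ onto the algebra for $p$.

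\section{A Symbol Calculus on Rough Boundaries}

Let $\Sp_0$ be the set of points of $\Sp$ at which evaluation of symbols extends to a character of the scalar algebra $\Al$ that
vanishes on negligible operators. Characters have norm one, so $\Sp_0$ is closed and we obtain a continuous homomorphism
$\s:\Al\to C(\Sp_0)$. Its range contains $\xi$ and $C(\K)$, so it is dense by the Stone--Weierstrass theorem. Also,
$\s(A^\top)(\vartheta,\xi)=\s(A)(\vartheta,-\xi)^\top$. The next theorem says that there are enough such characters.

\begin{theorem}\label{calc}
A square matrix $A\in\Al$ is invertible in $\Al$ modulo negligible operators if and only if $\s(A)$ is invertible on $\Sp_0$.
\end{theorem}

\begin{proof}
Only sufficiency needs proof. By (F4) and polynomial approximation, the operators $\varphi(\theta)$ are central modulo negligible
operators. For $\vartheta\in\K$, let $\Al_\vartheta$ be the quotient of $\Al$ by the closed ideal generated by the negligible operators
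and the $\varphi(\theta)$ with $\varphi(\vartheta)=0$. In this quotient $\nu$ becomes the constant $\omega$. We claim:
\begin{equation}\label{local}
\parbox{11.5cm}{if $\Al_\vartheta\neq0$, then it is commutative and generated by the components of $R$, and each of its characters is
evaluation of the symbol at some $(\vartheta,\xi)\in\Sp$.}
\end{equation}
Granted this, $\det A$ is invertible in each $\Al_\vartheta$ by Gelfand's theorem, and (F5) finishes the proof. Below, the indices
$a,b$ refer to an orthonormal basis of $\omega^\perp$, and $S_\omega$ is the unit sphere of $\omega^\perp$.

\medskip
{\bf Step one:} {\tt The class of $T_K$ depends only on its symbol.} If $K$ vanishes on $\omega^\perp$, then $K=(\omega\cdot z)K_0$
with $K_0$ as in (F4), so $T_K=0$ in $\Al_\vartheta$. The function $\s(T_K)(\omega,\cdot)$ is the Fourier transform on $\omega^\perp$
of ${\rm p.v.}\,K|_{\omega^\perp}$. That transform is an isomorphism from the smooth odd kernels of degree $1-n$ on $\omega^\perp$ onto
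$C^\infty_{\rm odd}(S_\omega)$. Kernels on $\omega^\perp$ can be extended to $\R^n$, continuously, by a conical cutoff. In view of (F2),
there is thus a continuous linear map $\lambda:C^\infty_{\rm odd}(S_\omega)\to\Al_\vartheta$ such that
\[
T_K=\lambda\big(\s(T_K)(\omega,\cdot)\big)\quad\text{in }\Al_\vartheta .
\]
Set $\eta_a:=\lambda(\xi_a)$. Then $R_a=-i\eta_a/2$ and $\omega\cdot R=0$ in $\Al_\vartheta$.

\medskip
{\bf Step two:} {\tt Two quadratic identities.} Let $K,K'$ be vector kernels with $\widehat K=\zeta\,q(\zeta)$ and
$\widehat{K'}=\zeta\,q'(\zeta)$, where $q,q'$ are smooth, even, and homogeneous of degree $-2$. For $h\in L^{p'}$ and $f\in L^p$, the
fields $F=\mathcal T_Kh$ and $F'=\mathcal T_{K'}f$ are curl-free in $\Omega$. The form $F\wedge F'$ is therefore closed, and (F3) gives
$\int_\Sigma\nu\wedge F\wedge F'\,d\sigma=0$. The jump terms in (F2) are parallel to $\nu$ and drop out. Hence
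\[
T_K\wedge\nu\wedge T_{K'}=0
\]
as an operator. The symbol of $T_{K_a}$ is $\xi_ag(\xi)$, where $g(\xi)=\frac1{2\pi}\int q(\xi+\tau\omega)\,d\tau$, and every even
$g\in C^\infty(S_\omega)$ arises from some $q$. Passing to $\Al_\vartheta$, we get
\begin{equation}\label{q1}
\lambda(\xi_ag)\lambda(\xi_bg')=\lambda(\xi_bg)\lambda(\xi_ag')\quad\text{for all even }g,g'.
\end{equation}
(For $n=2$ this is trivial.)

Now take $K=K'=\nabla E_\Delta$. Then $F,F'$ are also divergence-free, and so is the Rellich tensor
$(F\cdot F')I-F\otimes F'-F'\otimes F$. The traces are given by $P_l:=R_l-\frac12\nu_l$, so (F3) yields
\[
\sum_{l=1}^n\big(P_l^\top\nu_cP_l-P_c^\top\nu_lP_l-P_l^\top\nu_lP_c\big)=0,\qquad 1\leq c\leq n.
\]
Multiply by $\omega_c$, sum over $c$, and pass to $\Al_\vartheta$. There $\omega\cdot P=\omega\cdot P^\top=-\frac12$ and
$\sum_lP_l^\top P_l=\frac14\sum_a\eta_a^2+\frac14$. It follows that
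\begin{equation}\label{q2}
\sum_a\eta_a^2=1 .
\end{equation}

\medskip
{\bf Step three:} {\tt Solving the identities.} By \eqref{q1} with $g=g'=1$, the $\eta_a$ commute. Next take $g=1$ in \eqref{q1},
multiply on the left by $\eta_a$, and sum. By \eqref{q2},
\[
\lambda(\xi_bg')=\eta_b\,\mu(g'),\qquad\text{where }\ \mu(g'):=\sum_a\eta_a\lambda(\xi_ag').
\]
For odd $h$, two applications of this formula give
\[
\mu(\xi_bh)=\sum_a\eta_a\lambda(\xi_b\xi_ah)=\eta_b\sum_a\eta_a\mu(\xi_ah)=\eta_b\sum_a\lambda(\xi_a^2h)=\eta_b\lambda(h).
\]
Consequently
\begin{equation}\label{q3}
\lambda(\xi_a\xi_bh)=\eta_a\eta_b\lambda(h).
\end{equation}
By induction, $\lambda(h)=h(\eta)$ for odd polynomials $h$. These are dense in $C^\infty_{\rm odd}(S_\omega)$, so the commuting elements
$\eta_a$ generate $\Al_\vartheta$.

Let $\chi$ be a character of $\Al_\vartheta$, and let $z_a:=\chi(\eta_a)$. The distribution $h\mapsto\chi(\lambda(h_{\rm odd}))$ on
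$S_\omega$ is nonzero by \eqref{q2}. By \eqref{q3} it is annihilated by each function $\xi_a\xi_b-z_az_b$. Thus $z=\pm\xi$ for any $\xi$ in
its support, and in particular $z\in S_\omega$. By density, $\chi(\lambda(h))=h(z)$ for all odd $h$. This proves \eqref{local}.
\end{proof}

\begin{lemma}\label{eig}
In the compact regime $\Sp_0=\Sp$. Moreover, for each $(\vartheta,\xi)\in\Sp$ there is a weakly null sequence of unit vectors
$f_i\in L^p(\Sigma)$ such that $\|Af_i-\s(A)(\vartheta,\xi)f_i\|_p\to0$ for all scalar $A\in\Al$.
\end{lemma}

\begin{proof}
Let $h_\rho(x):=\sup_{s<\rho}\big|{\rm p.v.}\int_{|x-y|<s}\nabla E_\Delta(x-y)\,d\sigma(y)\big|$. By (F2), $h_\rho\in L^p$ and
$h_\rho\downarrow0$ a.e. as $\rho\downarrow 0$. Hence almost every $x\in\Sigma$ has the following properties: $h_\rho(x)\to0$; $x$ is a Lebesgue point of
$\theta$ and of each $h_{1/l}^p$, $l\in\mathbb N$; and, by De Giorgi's theorem, the blow-ups of $\sigma$ at $x$ converge weakly to
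Lebesgue measure on $H:=\nu(x)^\perp$.

Fix such an $x$ and $\varphi\in C_c^\infty(\R^n)$, and put $f_r:=r^{-(n-1)/p}\varphi((\cdot-x)/r)$. Split the kernel of $R$ by a smooth
radial cutoff at distance $\varepsilon r$, and rescale. The far part of $Rf_r$ converges locally uniformly to the corresponding integral
over $H$, and is uniformly $O(|z|^{1-n})$ at infinity. The near part is supported in a fixed ball and bounded by
$C\varepsilon+Ch_{2\varepsilon r}$, so the upper limit of its $L^p$ norm as $r\to0$ is at most $C\varepsilon$. Let $R^H$ denote the Riesz
transforms of $H$. For a unit vector $\xi\in H$ we obtain
\[
\|(R+\tfrac i2\xi)f_r\|_p\to\|(R^H+\tfrac i2\xi)\varphi\|_{L^p(H)},\qquad\|f_r\|_p\to\|\varphi\|_{L^p(H)},\qquad
\|(\theta-\theta(x))f_r\|_p\to0 .
\]
If $\varphi=e^{is\xi\cdot z}\psi(z)$ and $s\to\infty$, the first limit tends to $0$ and the second stays fixed.

The values $\theta(x)$ are dense in $\K$. Given $(\vartheta,\xi)\in\Sp$, a diagonal argument therefore gives unit vectors $f_i$ with
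shrinking supports such that $(\theta-\vartheta)f_i\to0$ and $(R+\frac i2\xi)f_i\to0$. The operators $A\in\Al$ with
$(A-\chi(A))f_i\to0$ for some scalar $\chi(A)$ form a closed subalgebra. It contains $R$, and it contains the ideal defining
$\Al_\vartheta$, on which $\chi=0$. By \eqref{local} it is all of $\Al$, and $\chi$ is evaluation at $(\vartheta,\xi)$.
\end{proof}

\section{Whitney Arrays and Other Admissible Spaces}

Call a closed subspace $Y\subseteq L^p(\Sigma)^r$ \emph{admissible} if \eqref{adm} holds on $\Sp_0$ for some $G,Q\in\Al$. The spaces
$Y(\vartheta,\xi)$ are its \emph{fibers}.

\begin{lemma}\label{sub}
Let $Y,Y'$ be admissible, and let $A\in\Al$ map $Y$ into $Y'$.
\begin{enumerate}[label=\textit{(\alph*)}]
\item $Y$ is the range of an idempotent $\Pi\in\Al$ whose symbol projects onto the fibers of $Y$. Also, $\ran G$ has finite codimension
in $Y$.
\item If $\s(A)$ maps the fibers of $Y$ onto those of $Y'$, there is $A'\in\Al$ with range in $Y$ such that $AA'-I$ has finite rank on
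$Y'$.
\item If $\s(A)$ is bijective between the fibers, then $A:Y\to Y'$ is Fredholm. In the compact regime the converse holds.
\end{enumerate}
\end{lemma}

\begin{proof}
The ranks of $\s(G)$ and $\s(Q)$ are lower semicontinuous and add up to $r$. They are therefore locally constant, and the Moore--Penrose
inverses of these symbols are continuous. Approximating the inverses by symbols, we find $B_1,B_2\in\Al$ such that
$Z:=GB_1+B_2Q$ has $|\s(Z)-I|<\frac12$.

The operators $I+t(Z-I)$, $0\leq t\leq1$, preserve $Y$. By Theorem~\ref{calc} they are invertible modulo negligible operators. Their
restrictions to $Y$ are thus semi-Fredholm (uniformly bounded below in the flat regime), and by continuity $Z|_Y=GB_1|_Y$ is Fredholm on
$Y$. Let $Z'$ be an inverse of $Z$ modulo finite rank. It lies in $\Al$, because any two inverses modulo negligible operators differ by a
negligible operator. Then $GB_1Z'-I$ has finite rank on $ZY$, and hence on $Y$.

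Extend $(I-GB_1Z')|_Y$ to a finite rank operator with values in $Y$, and add it to $GB_1Z'$. The result is an idempotent $\Pi\in\Al$ onto
$Y$. Since $\Pi G=G$ and $Q\Pi=0$, its symbol has the stated range. This proves {\it (a)}. For {\it (b)}, apply the same argument to $Y'$,
with $A\Pi$ in the role of $G$.

If $\s(A)$ is injective on the fibers, then the column $(A,Q)$ has injective symbol. By Theorem~\ref{calc} and the density of symbols, it
has a left inverse modulo negligible operators. Together with {\it (b)}, this gives the Fredholm property. Conversely, suppose that
$\s(A)v=0$ for some $v\neq0$ in a fiber of $Y$. With $f_i$ as in Lemma~\ref{eig}, the sequence $\Pi(f_iv)\in Y$ is weakly null and does not
tend to $0$, while $A\Pi(f_iv)\to0$. So $A$ is not Fredholm. Surjectivity on the fibers follows by applying this to
$\Pi^\top A^\top:\ran\Pi'^\top\to\ran\Pi^\top$, where $\Pi'$ is the idempotent for $Y'$.
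\end{proof}

For a family $U=(U_\gamma)_{|\gamma|=k}$ of $\C^M$-valued functions and $|\beta|=k-1$, set $U^\beta:=(U_{\beta+e_a})_{1\leq a\leq n}$. Define
\[
\W_k=\W_k^p:=\Big\{U\in L^p:\ \int_\Sigma\nu\wedge U^\beta\wedge\nabla\varphi\,d\sigma=0\ \text{ for all }|\beta|=k-1,\
\varphi\in C_c^\infty(\R^n)\Big\}.
\]
These are the compatibility conditions on the top-order components of a Whitney array. They are void if $k=0$ or $n=2$. By (F3),
$\W_k$ contains $\nabla^ku|_\Sigma$ whenever $u\in C^\infty(\Omega)$, this trace exists, and $\N(\nabla^ku)\in L^p$. Let
$\mathring\W_k\subseteq\W_k$ be the closure of $\{\nabla^kw|_\Sigma:w\in C_c^\infty(\R^n)^M\}$.

\begin{lemma}\label{whit}
$\W_k$ is a data space with fibers $W_k:=\{D^kw(0):w\in C^\infty(\R)^M\}$, which have dimension $(k+1)M$. The expressions $G_k,Q_k$ in
\eqref{adm} may be chosen so that $\ran G_k\subseteq\mathring\W_k$.
\end{lemma}

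\begin{proof}
We may assume $M=1$. Then $W_k$ is the space of symmetric $k$-tensors over ${\rm span}(\omega,\xi)$. It is spanned by the families
$((\xi+\tau\omega)^\gamma)_\gamma$, $\tau\in\R$.

Let $q$ be smooth, homogeneous of degree $-k-1$, and of parity $(-1)^{k+1}$. Define $K=(K_\gamma)$ by
$\widehat K_\gamma=(i\zeta)^\gamma q$. We claim that $T_K$ maps into $\mathring\W_k$. Let $\psi$ be radial, with
$\widehat\psi\in C_c^\infty$ equal to $1$ near $0$, and let $\psi_\varepsilon=\varepsilon^{-n}\psi(\cdot/\varepsilon)$. Then
$K*\psi_\varepsilon-K*\psi_{1/\varepsilon}$ is the $k$-th gradient of a Schwartz function. So its convolution with $f\sigma$ belongs to
$\mathring\W_k$ when $f$ is Lipschitz with compact support. As $\varepsilon\to0$, the contribution of $K*\psi_{1/\varepsilon}$ tends to $0$ in
$L^p$. The function $K*\psi_\varepsilon-K\mathbf 1_{|z|>\varepsilon}$ is odd and bounded by $C\varepsilon(\varepsilon+|z|)^{-n}$. Its
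contribution is dominated by the Hardy--Littlewood maximal function of $f$, and tends to $0$ wherever the blow-ups of $\sigma$ are flat.
The claim follows.

The symbols of these operators lie in $W_k$. Concentrating $q$ near the lines through the vectors $\xi+\tau\omega$ shows that they span
$W_k$. By compactness, finitely many $q$ suffice for all $(\omega,\xi)$, and these define $G_k$.

Set $Q_kU:=(R\wedge\nu\wedge U^\beta)_\beta$. By the claim with $k=1$, the range of $R$ on $L^{p'}$ consists of limits of gradients of test
functions. Hence $Q_k$ vanishes on $\W_k$. Finally, $\s(Q_k)U=0$ means that each $U^\beta$ lies in the complex span of $\omega$ and $\xi$,
that is, $U\in W_k$.
\end{proof}

\section{The Multi-Layer Operator Associated with an Elliptic System}

Set $j:=N-1-k$, and write $L(\zeta)=\sum_{|\gamma|=k}L_\gamma(\zeta)\zeta^\gamma$ with $L_\gamma$ homogeneous of degree $j+1$. For
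$V=(V_\gamma)_{|\gamma|=k}$, put
\[
\A(\zeta)V:=\sum_\gamma L_\gamma(\zeta)V_\gamma,\qquad \rho(\zeta)V:=(\zeta\wedge V^\beta)_{|\beta|=k-1}.
\]
Every $V\in\Ha$ satisfies $\A(\partial)V=0$ and $\rho(\partial)V=0$. Exchanging one index at a time expresses
$\zeta^{\gamma'}V_\gamma-\zeta^\gamma V_{\gamma'}$ through $\rho(\zeta)V$, with coefficients of degree $k-1$. So there are matrix
polynomials $C_\gamma$, homogeneous of degree $N-1$, such that
\begin{equation}\label{syz}
L(\zeta)V_\gamma=\zeta^\gamma\A(\zeta)V+C_\gamma(\zeta)\rho(\zeta)V .
\end{equation}
Let $E$ be the standard two-sided fundamental solution of $L$ (see \cite{DM}). For $|\alpha|=N-1$, $\partial^\alpha E$ is the kernel with
Fourier transform $(i\zeta)^\alpha L(i\zeta)^{-1}$. For $U=(U_\gamma)_{|\gamma|=k}$ and $g=(g_\beta)_{|\beta|=j}$ in $L^p$, define
\[
\Pot(U,g)_\gamma:=E*\Big[\partial^\gamma\sum_\beta\partial^\beta(g_\beta\sigma)-C_\gamma(\partial)\big(\rho(\nu)U\sigma\big)\Big],
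\]
with all derivatives placed on $E$. By (F2), the traces $\Pot_\pm(U,g)$ from $\Omega_\pm$ are given by expressions.

\begin{lemma}\label{pot}
$\Pot$ maps $\mathring\W_k\times L^p$ boundedly into $\Ha$.
\end{lemma}

\begin{proof}
The set $\{\nabla^ku:Lu=0\text{ in }\Omega\}$ is closed under locally uniform convergence. By (F2), it suffices to show that it contains
$\Pot(U,g)$ when $g$ has compact support and $U=\nabla^kw|_\Sigma$, $w\in C_c^\infty$. This is clear for $\Pot(0,g)$. The function
$X:=\mathbf 1_\Omega\nabla^kw$ satisfies $\rho(\partial)X=-\rho(\nu)U\sigma$, so \eqref{syz} gives
\[
\Pot(U,0)=X-\nabla^kE*\A(\partial)X\quad\text{off }\Sigma .
\]
In $\Omega$ this is the $k$-th gradient of $w-E*\A(\partial)X$. That function is a null-solution of $L$ there, since
$\A(\partial)X=Lw$ in $\Omega$.
\end{proof}

The same construction works on the line, with $\partial$, $\mathbf 1_\Omega$, $\nu$, $\sigma$ replaced by $D$,
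$\mathbf 1_-:=\mathbf 1_{t<0}$, $\omega$, and the Dirac mass $\delta_0$. Let $\Phi=\Phi(U,g)$ be the unique $L^2$ solution of
\begin{equation}\label{model}
L(D)\Phi_\gamma=D^\gamma\sum_\beta D^\beta(g_\beta\delta_0)-C_\gamma(D)\big(\rho(\omega)U\delta_0\big).
\end{equation}
For any kernel $K$, the function $\frac1{2\pi}\int e^{it\tau}\widehat K(\xi+\tau\omega)\,d\tau$ tends to
$\s(T_K)\pm\frac1{2i}\widehat K(\omega)$ as $t\to0^\mp$. Hence $\s(\Pot_\pm)(U,g)=\Phi(0^\mp)$. We record two properties of $\Phi$.
\begin{enumerate}[label=(M\arabic*)]
\item If $U\in W_k$, then on each half-line $\Phi=D^kv$ for a solution of $L(D)v=0$ that decays on that half-line. This follows from
the proof of Lemma~\ref{pot}.
\item If $v\in\M$ and $U=D^kv(0)$, then $\Phi(U,g)=\mathbf 1_-D^kv$ if and only if
\begin{equation}\label{con}
\A(D)(\mathbf 1_-D^kv)=\sum_\beta D^\beta(g_\beta\delta_0),
\end{equation}
and such a $g$ exists.
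\end{enumerate}
The equivalence in (M2) follows from \eqref{syz}, \eqref{model}, and $\xi\cdot D=i$. For existence, note that the left side of \eqref{con}
is a combination of $\delta_0,\dots,\delta_0^{(j)}$, and that $(\xi\cdot D)^{j-a}(\omega\cdot D)^a=i^{j-a}(d/dt)^a$.

The next theorem provides the Calder\'on projector. It also shows that the conormal derivative of a solution is obtained from its trace by
an operator in $\Al$.

\begin{theorem}\label{hardy}
There are $\Theta\in\Al$ and a closed subspace $\Ha^0\subseteq\Ha$ of finite codimension such that, for $V\in\Ha^0$ and $U=V|_\Sigma$,
\begin{equation}\label{conormal}
\A(\partial)(\mathbf 1_\Omega V)=\sum_{|\beta|=j}\partial^\beta\big((\Theta U)_\beta\,\sigma\big)\quad\text{in }\R^n.
\end{equation}
The trace is an isomorphism of $\Ha^0$ onto an admissible space with fibers $\M_k(\omega,\xi)$. For $v\in\M$, the vector
$g=\s(\Theta)D^kv(0)$ satisfies \eqref{con}.
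\end{theorem}

\begin{proof}
If $j=0$, then (F3) gives \eqref{conormal} with $\Theta=-\A(\nu)$ and $\Ha^0=\Ha$. In the first three steps we prove \eqref{conormal} for
$j\geq1$. Write $P^t:=P(-\partial)^\top$ for the formal transpose of $P(\partial)$.

\medskip
{\bf Step one:} {\tt An auxiliary problem for $L^t$.} Apply Lemma~\ref{pot} to $L^t$, with $N-1$ and $p'$ in place of $k$ and $p$, and with
first argument in the range of $G_{N-1}$. This associates with a density $h\in L^{p'}$ a family $(Z_\gamma)_{|\gamma|=k}$ of null-solutions
of $L^t$. We have $\N(\nabla^{N-1}Z_\gamma)\in L^{p'}$, and the traces of $\nabla^{N-1}Z_\gamma$ are expressions applied to $h$. Put
\[
z:=\sum_\gamma(-\partial)^\gamma Z_\gamma,\qquad z_1:=\sum_\gamma C_\gamma^tZ_\gamma,\qquad
A(h,h'):=\nabla^jz|_\Sigma+(\nu^\beta h')_{|\beta|=j}.
\]
The transpose of \eqref{syz} gives $\A^tz+\rho^tz_1=0$ in $\Omega$. The expression $A$ maps $L^{p'}$ into $\W_j^{p'}$.

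We claim that $\s(A)$ maps onto $W_j$. Let $\M^t$ be the space $\M(\omega,\xi)$ for $L^t$. By (M1), (M2), and $\xi\cdot D=i$, the range of
$\s(A)$ consists of the vectors $D^jz(0)+(\omega^\beta c)_\beta$ with $z\in\M^t$, $c\in\C^M$. So we must show that
$(z(0),\dots,z^{(j-1)}(0))$ can be prescribed arbitrarily.

Identify solutions with their jets of order $N-1$ at $0$, and let $F_a\subseteq\C^{NM}$ be the space of jets whose first $a$ entries
vanish. The operators $L(D_{\omega,-\xi})$ and $L^t(D_{\omega,\xi})$ are formal transposes of each other. Their Green form pairs $v^{(a)}(0)$
with $z^{(b)}(0)$ only when $a+b\leq N-1$, and it is nondegenerate because $L(\omega)$ is invertible. Thus $F_{k+1}$ and $F_j$ are each
other's annihilators. The same is true of $\M(\omega,-\xi)$ and $\M^t$. Indeed, they annihilate each other by Green's formula, and their
dimensions count the roots of $\det L(-i\xi+\lambda\omega)$ with ${\rm Re}\,\lambda>0$ and ${\rm Re}\,\lambda<0$, respectively. Now \eqref{H}
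says that $\M(\omega,-\xi)\cap F_{k+1}=0$. Therefore $\M^t+F_j=\C^{NM}$, which is the claim.

By Lemma~\ref{sub}{\it (b)}, there is $A'\in\Al$ such that $AA'(\nabla^j\varphi|_\Sigma)=\nabla^j\varphi|_\Sigma$ for all $\varphi$ in a
subspace of finite codimension of $C_c^\infty(\R^n)^M$. Fix such a $\varphi$, take $(h,h')=A'(\nabla^j\varphi|_\Sigma)$, and set
$\psi:=\varphi-z$. Then
\[
\N(\nabla^j\psi)\in L^{p'},\qquad \nabla^j\psi|_\Sigma=(\nu^\beta h')_\beta .
\]

\medskip
{\bf Step two:} {\tt Decay of $\psi$ at the boundary.} Let $\varrho:={\rm dist}(\cdot,\Sigma)$. We show that, after a polynomial of degree
$<j$ is subtracted from $\psi$,
\begin{equation}\label{decay}
\N(\varrho^{-a}\nabla^{j-a}\psi)\in L^{p'},\qquad0\leq a\leq j .
\end{equation}
Let $F$ be a component of $\nabla^{j-1}\psi$. Integration along Harnack chains shows that $F$ has a trace $f$, that its truncated
nontangential maximal function is locally integrable, and that
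\[
|F(y)-f(x)|\leq C\varrho(y)\N(\nabla F)(x)
\]
for $y$ in the approach region at $x$. The aperture on the right is a larger one.

Since $\nu\wedge\nabla F=0$ on $\Sigma$, applying (F3) to the fields $\partial_a(F\chi)e_b-\partial_b(F\chi)e_a$ gives
$\int_\Sigma f\,\nu\wedge\nabla\chi\,d\sigma=0$ for $\chi\in C_c^\infty(\R^n)$. The measure $f\nu\sigma$ is thus curl-free, so it is the
gradient of a function locally of bounded variation. That function is constant on $\Omega_+$ and on $\Omega_-$. As
$\nabla\mathbf 1_\Omega=-\nu\sigma$, the function $f$ is constant.

Subtracting a polynomial of degree $j-1$ makes all these constants zero, and gives \eqref{decay} for $a=1$. The components of
$\nabla^{j-2}\psi$ now have gradients with zero trace, and we repeat the argument.

\medskip
{\bf Step three:} {\tt The conormal derivative.} Let $V\in\Ha$. In $\Omega$ we have $\A^t\varphi=\A^t\psi-\rho^tz_1$, while
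$\A(\partial)V=0$ and $\rho(\partial)V=0$. By the Leibniz rule, $V\cdot\A^t\varphi={\rm div}\,J$, where $J$ is a sum of constant coefficient
bilinear forms in the pairs $(V,z_1)$ and $(\nabla^aV,\nabla^{j-a}\psi)$, $0\leq a\leq j$.

Interior estimates give $\N(\varrho^a\nabla^aV)\in L^p$. Since $V$ has a trace, they also show that $\varrho^a\nabla^aV$ has zero trace for
$a\geq1$. By \eqref{decay}, $\N J\in L^1$, and only the pairs $(V,z_1)$ and $(V,\nabla^j\psi)$ contribute to the trace of $J$. So (F3) yields
\[
\int_\Omega V\cdot\A^t\varphi\,dx=\int_\Sigma U\cdot A_1(\nabla^j\varphi|_\Sigma)\,d\sigma ,
\]
with $A_1\in\Al$ independent of $V$ and $\varphi$. For $\Theta:=(-1)^jA_1^\top$, this is \eqref{conormal} tested against $\varphi$. Requiring
it for all test functions imposes finitely many further continuous linear conditions on $V$. These define $\Ha^0$.

\medskip
{\bf Step four:} {\tt The space of traces.} Now let $j\geq0$ and $V\in\Ha^0$. By (F3), $\rho(\partial)(\mathbf 1_\Omega V)=-\rho(\nu)U\sigma$.
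Together with \eqref{syz} and \eqref{conormal}, this shows that $\mathbf 1_\Omega V-\Pot(U,\Theta U)$ is a null-solution of $L$ in all of
$\R^n$. If $\Omega$ is bounded, this solution tends to $0$ at infinity. If $\Sigma$ is unbounded, the nontangential bounds show that the
integral of its $p$-th power over a ball of large radius $r$ is $O(r)$. In either case it vanishes, by interior estimates. Thus
\begin{equation}\label{rep}
\mathbf 1_\Omega V=\Pot(U,\Theta U)\quad\text{off }\Sigma .
\end{equation}
In particular $\|\N V\|_p\leq C\|U\|_p$, and the trace is an isomorphism of $\Ha^0$ onto a closed subspace.

This subspace is annihilated by $QU:=(U-\Pot_+(U,\Theta U),\,Q_kU)$. Let $G$ be the operator $(h,g)\mapsto\Pot_+(G_kh,g)$, preceded by a
projection onto the subspace of those $(h,g)$ whose potential lies in $\Ha^0$. That projection differs from $I$ by a finite rank
operator. By (M1) and (M2), $\ran\s(G)=\M_k$. By (M1), $\ker\s(Q)\subseteq\M_k$. Since $QG=0$, the trace space is admissible with fibers
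$\M_k$.

Finally, let $U=D^kv(0)$ with $v\in\M$, and let $g=\s(\Theta)U$. Take both traces in \eqref{rep}, compose with $G$, and pass to symbols.
This gives $\Phi(0^-)=U$ and $\Phi(0^+)=0$. By (M1), and \eqref{H} for $\pm\omega$, we get $\Phi=\mathbf 1_-D^kv$. Then \eqref{con} follows
from (M2).
\end{proof}

\section{Proof of the Main Results}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{hardy}, the problem is, up to finite dimensions, the operator $B$ acting from an admissible space with fibers $\M_k$ to
$Y$. Item {\it (ii)} is therefore a consequence of Lemma~\ref{sub}{\it (c)} and Lemma~\ref{eig}.

Suppose {\it (i)} fails. Then there is a sequence $(\Omega_i,\theta_i,Y_i)$ with $\|\theta_i\|_{\rm BMO}\to0$ such that the $i$-th problem has
no inverse of norm at most $i$. This places us in the flat regime. There $\Ha^0=\Ha$, and Lemma~\ref{sub}{\it (c)} gives uniformly bounded
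inverses for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{neu}]
As above, it suffices to work in the flat regime. Take $L_\gamma(\zeta)=\sum_\alpha A_{\alpha\gamma}\zeta^\alpha$, so that $j=m-1$. By
\eqref{conormal}, condition \eqref{NP} says that $\Theta U+f$ annihilates $\mathring\W_j^{p'}$. By Lemmas~\ref{sub}{\it (a)} and
\ref{whit}, this space equals $\W_j^{p'}$ and is the range of an idempotent $\Pi\in\Al$. So \eqref{NP} is the equation
\[
\Pi^\top\Theta U=-\Pi^\top f .
\]
The space $\ran\Pi^\top$ is admissible, with fibers of dimension $mM=\dim\M_m$.

Suppose that $\s(\Pi^\top\Theta)$ annihilates $D^mv(0)$ for some $v\in\M$. Then $g=\s(\Theta)D^mv(0)$ annihilates $W_j$, which means that
$\sum D^\beta(g_\beta\delta_0)=0$. By \eqref{con}, $v$ satisfies \eqref{NSL}, and hence $v=0$. The symbol of $\Pi^\top\Theta$ is thus bijective
between the fibers, and Lemma~\ref{sub}{\it (c)} applies.
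\end{proof}

The last two proofs use the Dirac operator $\Dir:=\cl(\partial)$. Here $\cl$ is an irreducible Clifford multiplication by Hermitian
matrices, with $\cl(\zeta)^2=|\zeta|^2$. Consider a bounded Ahlfors regular domain with uniformly rectifiable boundary. By (F3), a solution of
$\Dir u=0$ with $\N u\in L^2$ and trace $f$ is the Cauchy integral $-\mathcal T_{\cl(\nabla E_\Delta)}(\cl(\nu)f)$. By (F2), the operator
\[
P:=\tfrac12-\cl(R)\cl(\nu)
\]
is then a projection of $L^2$ onto the space $\mathbb H_+$ of these traces. Likewise, $I-P$ projects onto the space $\mathbb H_-$ of traces
of decaying exterior solutions (cf.\ \cite{MMT}). Since $P^*=\cl(\nu)(I-P)\cl(\nu)$, we have
\begin{equation}\label{lag}
\mathbb H_\pm^\perp=\cl(\nu)\mathbb H_\pm .
\end{equation}
The involution $\mathcal C:=2P-I$ has symbol $i\cl(\xi)\cl(\omega)$, which anticommutes with $\cl(\omega)$. Set
$\pi_\pm:=\frac12(I\pm\cl(\nu))$.

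\begin{proof}[Proof of Theorem~\ref{index}]
The Fredholm criterion is a case of Lemma~\ref{sub}{\it (c)}, and compact expressions have zero symbol by Lemma~\ref{eig}. For $p=2$, the
quotient of $\Al$ by the compact operators is a $C^*$-algebra. If $\s(A)=0$, then $A^*A$ has spectrum $\{0\}$ in this quotient by
Theorem~\ref{calc}, so $A$ is compact. Thus $\s$ identifies the quotient with $C(\Sp)$. By interpolation, an expression with zero symbol is
compact on every $L^p$.

The index of an operator which is Fredholm on every $L^p$, $1<p<\infty$, does not depend on $p$ \cite{Sn}. So we prove \eqref{ind} for $p=2$.

\medskip
{\bf Step one:} {\tt Reduction to the Cauchy operator.} A class in $K_c^0(\mathcal E)$ is given by continuous projection-valued functions
$q_1,q_2$ on $\K$ and an isomorphism between their ranges over $\Sp$. The isomorphism is the symbol of a Fredholm operator
$q_1(\theta)L^2\to q_2(\theta)L^2$. The index of this operator is additive, homotopy invariant, and zero for symbols independent of $\xi$.
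Hence both sides of \eqref{ind} are homomorphisms on $K_c^0(\mathcal E)\cong K^{n-1}(\K)$.

The latter isomorphism is the Thom isomorphism for the spin structure that $\mathcal E$ inherits from $\R^n$. Up to a sign depending only
on $n$, it is given by the Clifford symbol $i\cl(\xi)\cl(\omega)$ \cite{ABS}. It therefore suffices to treat the following operators.
\begin{itemize}
\item For $n$ even and $\kappa=[g]$, with $g$ invertible on $\K'$: the operator $Pg(\theta)P$ on $\mathbb H_+$. In this case $P$, $\Dir$ and
$\mathbb H_+$ are restricted to half-spinors.
\item For $n$ odd and $\kappa=[q]$, with $q$ an orthogonal projection on $\K'$: the operator $q(\theta)\pi_-\mathcal C$ from
$q(\theta)\pi_+L^2$ to $q(\theta)\pi_-L^2$.
\end{itemize}
Here $g$ and $q$ act on an auxiliary tensor factor $\C^r$.

\medskip
{\bf Step two:} {\tt Smoothing the coefficient.} For $x\in\overline\Omega$ and $t>0$, let $\theta_t(x)$ be the average of $\theta$ against
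$(\max\{2\,{\rm dist}(x,\Sigma),t\}-|x-y|)_+\,d\sigma(y)$. Put $\theta_0:=\theta$ on $\Sigma$. Since $\theta\in{\rm VMO}$, the map
$t\mapsto\theta_t|_\Sigma$ is continuous in ${\rm BMO}$ and in $L^2$ for $t\geq0$. Also, $\theta_t(x)\in\K'$ when $t$ and
${\rm dist}(x,\Sigma)$ are small.

For $\varphi\in C(\K')$, the multiplications by $\varphi(\theta_t)$ and their adjoints are strongly continuous in $t$. The compact operators
$[\mathcal C,\varphi(\theta_t)]$ are norm continuous in $t$. This follows from (F4) for coordinate functions, from the Leibniz rule for
polynomials, and by approximation in general. So $(L^2,\ \varphi\mapsto\varphi(\theta_t),\ \mathcal C)$ is a homotopy of Fredholm modules over
$C(\K')$ in Kasparov's sense. For odd $n$ it is graded by $\cl(\nu)$, after the compact even part of $\mathcal C$ is dropped. The indices in
Step one are the pairings of these modules with $\kappa$, so they do not change when $\theta$ is replaced by $\theta_t$ \cite[Ch.~VIII]{Bl}.

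Let $O:=\Omega\setminus\overline{\Omega'}$. For small $t$, the coefficient $g(\theta_t)$, or $q(\theta_t)$, is continuous on $\overline O$,
and $\theta_t=\widetilde\theta$ on $\partial\Omega'$. Approximate the coefficient uniformly on $\overline O$ by a smooth invertible matrix, or
a smooth orthogonal projection, again called $g$ or $q$.

Modulo compact operators, the Cauchy projection of $O$ is $P_\Omega\oplus(I-P_{\Omega'})$. So the index of the corresponding operator on
$\partial O$ is the index on $\Sigma$ minus the index on $\partial\Omega'$. The $\widehat A$-class of a hypersurface is $1$. By the
Atiyah--Singer theorem \cite{AS}, in its Toeplitz form \cite{BD} when $n$ is even, the index on $\partial\Omega'$ is thus the right side of
\eqref{ind}. It remains to prove that the index on $\partial O$ is zero.

\medskip
{\bf Step three:} {\tt Cobordism.} All objects now refer to $O$. Let $\mathcal X$ be the space of $u\in L^2(O)$ such that
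\[
\Dir(\mathbf 1_Ou)=F-\cl(\nu)f\sigma\quad\text{for some }F\in L^2(O),\ f\in L^2(\partial O).
\]
We write $F=\Dir u$ and $f=\Tr u$, and use the norm $\|F\|_2+\|f\|_2$. Let $\mathcal V:L^2(O)\to H^1_{\rm loc}(\R^n)$ be the volume potential
of $\Dir$. It maps into $\mathcal X$, and $\Tr\mathcal V$ is compact by the compactness of the Sobolev trace on a compact Ahlfors regular set.
By duality, the Cauchy integral is compact from $L^2(\partial O)$ to $L^2(O)$. Each $u\in\mathcal X$ is the sum of $\mathcal VF$ and the
Cauchy integral of $f$, so $\mathcal X$ embeds compactly in $L^2(O)$.

If $F=0$, the Cauchy integral of $f$ vanishes outside $\overline O$, and then $f\in\mathbb H_+$ by (F2). Consequently
$u\mapsto(\Tr(u-\mathcal V\Dir u),\Dir u)$ identifies $\mathcal X$ with $\mathbb H_+\oplus L^2(O)$. Smooth coefficients act on $\mathcal X$,
commute with $\Tr$, and commute with $\Dir$ modulo compact operators.

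Let $n$ be even. Multiplication by $g$ is invertible on $\mathcal X$. In the above decomposition it equals $PgP\oplus g$ modulo compact
operators. So $\ind PgP=0$.

Let $n$ be odd. By \eqref{lag}, the maps $\pi_\pm:\mathbb H_+\to\pi_\pm L^2$ are isomorphisms. Hence
\[
B_\pm:=(\Dir\mp I,\ \pi_\pm\Tr):\mathcal X\longrightarrow L^2(O)\oplus\pi_\pm L^2(\partial O)
\]
are Fredholm of index $0$. They commute with $q$ modulo compact operators. Their compressions by $q$ and by $I-q$ are therefore Fredholm,
with indices adding up to $0$. By (F3) for $\Dir u\in C_c^\infty(O)$, and then by density,
\[
2\,{\rm Re}\,\langle\Dir u,u\rangle_{L^2(O)}=\|\pi_+\Tr u\|_2^2-\|\pi_-\Tr u\|_2^2,\qquad u\in\mathcal X .
\]
If $u=qu$ and $qB_\pm u=0$, this identity gives $2\|u\|_2^2=-\|\pi_\mp\Tr u\|_2^2$, so $u=0$. The same holds for $I-q$. All the compressions
are thus injective, and so each has index $0$.

Finally, $\mathcal C\Tr-\Tr$ and $\pi_-\mathcal C\pi_-$ are compact. Hence $qB_-=(I\oplus q\pi_-\mathcal C)\,qB_+$ on $q\mathcal X$, modulo
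compact operators. Thus $q\pi_-\mathcal C:q\pi_+L^2\to q\pi_-L^2$ has index $0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
For $1\leq a\leq n$ and real $\lambda\neq0$, let $u$ and $v$ each be a pair of spinor fields, and consider the problem
\[
\Dir u=\Dir v=0,\qquad u|_\Sigma-g(\nu)\cl(\nu)v|_\Sigma=f,\qquad
g(\nu):=\begin{pmatrix}1&\nu_a\\ \nu_a&\nu_a^2-\lambda\end{pmatrix}.
\]
In $\Omega_-$ we require decay at infinity. The space $\M_0$ for $\Dir$ is an eigenspace of $i\cl(\xi)\cl(\omega)$. The matrix $\cl(\omega)$
maps it onto the complementary eigenspace, and the invertible matrix $g(\omega)$ preserves both. So \eqref{SL} holds for all normals.

Suppose that all these problems are Fredholm on both sides of $\Sigma$. We show that $\nu\in{\rm VMO}$. Let $\Pi$ be the orthogonal
projection onto $\mathbb H_+^\perp$. By \eqref{lag}, the interior problem is Fredholm exactly when $\Pi g(\nu)\Pi$ is Fredholm on the range of
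$\Pi$. The Schur complement of this $2\times2$ operator matrix is $X^*X-\lambda$, where $X:=(I-\Pi)\nu_a\Pi$. As $\lambda\neq0$ is arbitrary,
$X$ is compact. Hence $(I-P)\nu_aP=(I-P)X^*P$ is compact. In the same way, the exterior problems show that $P\nu_a(I-P)$ is compact. It
follows that $[P,\nu_a]$ is compact, and therefore so is $[R,\nu_a]$.

We conclude with the median argument of \cite{LOR}. Let $\Delta$ be a surface ball of small radius $r$. By Ahlfors regularity, there are a
surface ball $\Delta'$ of the same radius and a unit vector $e$ such that $e\cdot\nabla E_\Delta(x-y)\geq cr^{1-n}$ on $\Delta\times\Delta'$.
Let $\mu$ be a median of $\nu_a$ on $\Delta'$, and set
\[
F_\pm:=\Delta\cap\{\pm(\nu_a-\mu)>0\},\qquad F'_\pm:=\Delta'\cap\{\pm(\nu_a-\mu)\leq0\}.
\]
Since $\sigma(F'_\pm)\geq\frac12\sigma(\Delta')$,
\[
\int_\Delta|\nu_a-\mu|\,d\sigma\leq C\sum_\pm\big|\big\langle[\nu_a,e\cdot R]\mathbf 1_{F'_\pm},\mathbf 1_{F_\pm}\big\rangle\big| .
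\]
The functions $r^{-(n-1)/2}\mathbf 1_{F'_\pm}$ tend weakly to $0$ in $L^2$ as $r\to0$. By compactness, the right side is $o(r^{n-1})$,
uniformly in $\Delta$. Thus $\nu\in{\rm VMO}$.
\end{proof}

\end{document}
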